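# Dimension reduction for Yamabe constants of products: the Akutagawa–Florit–Petean question and the Yamabe invariant of $S^2\times S^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akutagawa, Florit and Petean asked whether, for a Yamabe metric on a closed manifold $M^m$, the Yamabe constant of $M\times\mathbb R^n$ can be computed using functions of $\mathbb R^n$ alone. We show that the answer is no for all $m\ge3$ and $n\ge1$, on every $M$ that admits positive scalar curvature. We determine the exact factor by which equality can fail. For round spheres and $n=2,3$ we prove exact dimension reduction in an explicit range of frequencies. It follows that $\sigma(S^2\times S^2)>55>\sigma(\mathbb{CP}^2)$, and that the four-dimensional surgery constant $\Lambda_{4,1}$ also exceeds $55$.

## 1. Introduction

For $k\geq 3$ put $a_k=4(k-1)/(k-2)$. The Yamabe constant of a $k$-manifold $(X,h)$ with scalar curvature $s_h$ is
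$$Y(X,h)=\inf_{0\ne u\in C_c^\infty(X)}\frac{\int (a_k|\nabla u|^2+s_hu^2)}{\|u\|_{2k/(k-2)}^2}.$$
For closed $X$, we call $h$ a *Yamabe metric* if $u=1$ is a minimizer. The *Yamabe invariant* is $\sigma(X)=\sup_hY(X,h)$.

Throughout, $(M^m,g)$ is closed and connected, $m\geq2$, $N=m+n$ and $q=2N/(N-2)$. We write $y\in M$ and $x\in\mathbb R^n$. Let $Y_{\mathbb R^n}(M\times\mathbb R^n)$ be the infimum of the Yamabe quotient of the product over functions of $x$ alone. When $s_g$ is a positive constant, it is an explicit multiple of a Gagliardo–Nirenberg constant.

**Question** (Akutagawa–Florit–Petean [1], 2006). *Is $Y(M\times\mathbb R^n)=Y_{\mathbb R^n}(M\times\mathbb R^n)$ whenever $g$ is a Yamabe metric of positive scalar curvature?*

These constants matter for two reasons. First, if $s_g>0$, then [1, Theorem 1.1] gives
$$\sigma(M\times\Sigma)\ge Y(M\times\mathbb R^n)\quad\text{for every closed $n$-manifold }\Sigma.\tag{1}$$
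Second, Ammann, Dahl and Humbert [2] proved that a surgery of dimension $k\le N-3$ turning $X^N$ into $X'$ satisfies $\sigma(X')\ge\min\{\sigma(X),\Lambda_{N,k}\}$. The constant $\Lambda_{N,k}>0$ is governed by similar product spaces.

### Previous results

The answer is yes for $n=1$ and Einstein $g$ (Petean [14]). Petean and Ruiz [16] checked numerically, in low dimensions, that the $\mathbb R^n$-minimizer is linearly stable for every Yamabe metric.

Lower bounds for products were obtained in [3, 15, 17], and for surgery constants in [4, 17]. The best values known to me in the cases relevant here are tabulated below.

For $S^2\times S^2$, the best bound known to me is $\sigma>16\pi=50.26\ldots$, due to Böhm, Wang and Ziller [6]. By comparison, $\sigma(\mathbb{CP}^2)=12\sqrt2\,\pi=53.31\ldots$ (LeBrun). See [12] for a discussion.

### New results

**Theorem 1.** *Let $m\ge3$ and $n\ge1$, and suppose $M$ admits positive scalar curvature. Then*
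$$\inf_g\frac{Y(M\times\mathbb R^n)}{Y_{\mathbb R^n}(M\times\mathbb R^n)}=\left(\frac{(m-2)(N-1)}{(m-1)(N-2)}\right)^{m/N}<1,$$
*where $g$ ranges over the Yamabe metrics of positive scalar curvature on $M$.*

To state the positive results, define for $\lambda>0$
$$S_g(\lambda)=\inf_{0\ne u\in H^1(M\times\mathbb R^n)}\frac{\int(|\nabla u|^2+\lambda u^2)}{\|u\|_q^2}.$$
Let $\bar S_g(\lambda)$ be the same infimum over functions of $x$. For constant scalar curvature $s>0$,
$$Y=a_NS_g(s/a_N),\qquad Y_{\mathbb R^n}=a_N\bar S_g(s/a_N).$$

**Theorem 2.** *Let $n\in\{2,3\}$ and $\mathrm{Ric}_g\ge m-1$. Put $\lambda_{2,2}=8/27$, and $\lambda_{m,n}=(m-1)^2/4$ otherwise. Then $S_g(\lambda)=\bar S_g(\lambda)$ for $0<\lambda\le\beta^2\lambda_{m,n}$, where*
$$\beta^m=\int_0^{\pi/2}\cos^{m-1}t\,dt\Big/\int_0^{\operatorname{diam}(M)/2}\cos^{m-1}t\,dt\ \ge1.$$
*In particular, the Question has answer yes for $n=2$ and every non-simply-connected spherical space form of dimension $2$ or $3$.*

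**Theorem 3.** *For $n\in\{2,3\}$, both $Y(S^m\times\mathbb R^n)$ and $\Lambda_{N,n-1}$ are at least*
$$\left(\frac{(m-1)(N-1)}{m(N-2)}\right)^{m/N}Y_{\mathbb R^n}(S^m\times\mathbb R^n).$$
*Moreover, with $B=\pi\sqrt{307.2}>55$,*
$$Y(S^2\times\mathbb R^2)\ge\tfrac{2\sqrt2}{3}\,Y_{\mathbb R^2}(S^2\times\mathbb R^2)\ge B,\qquad \Lambda_{4,1}\ge B.$$

**Corollary 4.**

1. *$\sigma(S^2\times\Sigma)>55>\sigma(\mathbb{CP}^2)$ for every closed surface $\Sigma$, in particular for $\Sigma=S^2$.*
2. *$\mathbb{CP}^2$ minimizes $\sigma$ among rational complex surfaces.*
3. *Every finitely presented group is the fundamental group of a closed $4$-manifold with $\sigma>55$.*

In the table, starred entries use the numerical values of $Y_{\mathbb R^n}$ in [1]. No theorem depends on those values.

| Quantity | Previous lower bound | New lower bound |
|---|---|---|
| $\sigma(S^2\times S^2)$ | 50.26 [6] | 55.06 (56.0\*) |
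| $Y(S^2\times\mathbb R^2)$ | 48.3 [17] | 55.06 (56.0\*) |
| $Y(S^2\times\mathbb R^3)$ | 59.2 [17] | 64.1\* |
| $Y(S^3\times\mathbb R^2)$ | 65.5 [17] | 72.8\* |
| $\Lambda_{4,1}$ | 43.9 [17] | 55.06 |
| $\Lambda_{5,1}$ | 56.7 [17] | 72.8\* |
| $\Lambda_{5,2}$ | 49 [17] | 64.1\* |
| $\Lambda_{9,1}$ | 109.2 [4] | 145.3\* |

Theorem 1 settles the Question as posed. We do not decide whether equality holds in the special case of round spheres with $n\ge2$.

### Method

The theme of dimension reduction comes from Hong and Jin's work [8] on the nonlinear Schrödinger equation with strong partial confinement. They bound the energy below by a Gagliardo–Nirenberg inequality proved slice by slice, first in the free variable and then in the confined ones (their Lemma 2.2). They bound it above by factorized states (their Lemma 3.1). The ground state then reduces to the lower-dimensional one. Terracini, Tzvetkov and Visciglia [18] proved a related small-mass reduction on products.

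We treat $M$ as the confined variable. Section 2 proves a similar, but sharp, slicing inequality. Section 3 builds a strongly confining trap inside a Yamabe metric, in which factorized states saturate that inequality. For spheres, Section 4 extends the range of reduction by a rearrangement in hyperbolic space.

## 2. A sharp slicing inequality

Let $\kappa=\inf\int_{\mathbb R^n}(|\nabla f|^2+f^2)/\|f\|_q^2$. By scaling,
$$\int_{\mathbb R^n}(|\nabla f|^2+\mu f^2)\ge\kappa\mu^{m/N}\|f\|_q^2\qquad(\mu\ge0),\tag{2}$$
and the constant is sharp. Thus $\bar S_g(\lambda)=\kappa\operatorname{Vol}(M)^{2/N}\lambda^{m/N}$.

In Sections 2 and 3 we assume $m\ge3$ and put $p=2m/(m-2)$. Note that $2<q<p$.

**Proposition 5.** *Let $g$ be a unit-volume Yamabe metric with scalar curvature $s>0$, and put $\lambda_*=s/a_m$. For $0<\lambda\le\lambda_*$ and $u\in H^1(M\times\mathbb R^n)$,*
$$\int(|\nabla u|^2+\lambda u^2)\ge\kappa\lambda^{m/N}\|u\|_q^2+\Big(1-\frac\lambda{\lambda_*}\Big)\int|\nabla_yu|^2.$$

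*Proof.* We may assume $u\in C_c^\infty$ and $\|u\|_q=1$. Put
$$\varphi(y)=\|u(y,\cdot)\|_{L^2(\mathbb R^n)},\qquad A(y)=\int_{\mathbb R^n}|u(y,x)|^q\,dx.$$
Then $\int_MA=1$. The function $\varphi$ is Lipschitz, and $|\nabla\varphi|^2\le\int|\nabla_yu|^2dx$ by Cauchy–Schwarz.

Apply (2) on each slice with $\mu=\lambda A(y)^{2/m}$. Since $2/N+2/q=1$,
$$\int_{\mathbb R^n}|\nabla_xu|^2dx+\lambda A^{2/m}\varphi^2\ge\kappa\lambda^{m/N}A.$$
Hölder's inequality and the Yamabe property give
$$\int_MA^{2/m}\varphi^2\le\|\varphi\|_p^2\le\|\varphi\|_2^2+\lambda_*^{-1}\|\nabla\varphi\|_2^2\le\int u^2+\lambda_*^{-1}\int|\nabla_yu|^2.$$
Integrating the slice inequality over $M$ finishes the proof. ∎

A similar use of Hölder's inequality, with Sobolev inequalities on both factors, appears in [3].

Proposition 5 shows that $S_g=\bar S_g$ on $(0,\lambda_*]$. For $\lambda<\lambda_*$ every minimizer is independent of $y$. It is therefore unique up to translations and multiples, by Kwong's theorem [11].

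Since $a_N<a_m$,
$$S_g(s/a_N)\ge S_g(s/a_m)=\bar S_g(s/a_m)=(a_N/a_m)^{m/N}\,\bar S_g(s/a_N).\tag{3}$$
The ratio in Theorem 1 is invariant under scaling of $g$, so (3) proves the inequality "$\ge$" there.

## 3. The counterexamples

We prove that the threshold $\lambda_*$ cannot be improved.

**Proposition 6.** *Suppose $M$ admits positive scalar curvature, and let $t\ge1$ and $\varepsilon>0$. There is a unit-volume Yamabe metric $g$ on $M$, with scalar curvature $s>0$, such that*
$$S_g(ts/a_m)\le(1+\varepsilon)^3\,\bar S_g(s/a_m).$$

Taking $t=a_m/a_N$ shows that (3) is sharp, which completes the proof of Theorem 1.

### Preliminaries

Test $S_g(\lambda)$ with $u=\varphi(y)f(x)$ and optimize over $f$ using (2). This gives
$$S_g(\lambda)\le\kappa\Big(1+\lambda\frac{\|\varphi\|_2^2}{\|\nabla\varphi\|_2^2}\Big)^{m/N}J_g(\varphi),\qquad J_g(\varphi)=\frac{\|\nabla\varphi\|_2^{2m/N}\|\varphi\|_2^{2n/N}}{\|\varphi\|_q^2}.\tag{4}$$
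The functional $J_g$ is unchanged when $g$ is multiplied by a constant.

Write $L_h=-a_m\Delta_h+s_h$. We use the existence of Yamabe minimizers and the standard small-energy estimate obtained by Moser iteration:

**(R)** Let $w_j>0$ solve $L_{h_j}w_j=Y_jw_j^{p-1}$ on an open set $U$, where $h_j$ converges smoothly and $Y_j\ge0$ is bounded. Suppose $\|w_j\|_{L^p(U)}\le1$ and $Y_j\|w_j\|_{L^p(U)}^{p-2}\to0$. Then $\sup_Kw_j\le C_K\|w_j\|_{L^p(U)}$ for each compact $K\subset U$ and all large $j$.

**Lemma 7.** *Let $X^m$ be closed and connected and admit positive scalar curvature, and let $o\in X$. There is a smooth path of metrics $h_\theta$, $0\le\theta\le1$, each flat near $o$, with $Y(X,h_0)=0$ and $Y(X,h_\theta)>0$ for $\theta>0$.*

*Proof.* By a theorem of Aubin, $X$ also carries a metric of negative scalar curvature. So there are metrics with $Y>0$ and with $Y<0$.

In normal coordinates at $o$, interpolate each of them with the Euclidean metric by a cutoff at scale $\delta$. As $\delta\to0$, the new metrics converge uniformly. Their scalar curvatures stay bounded and change only on a shrinking ball, so they converge in $L^{m/2}$. Hence the Yamabe constants converge, and we may take both metrics flat near $o$.

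After pulling one back by a diffeomorphism, the two metrics agree near $o$. Follow the linear segment from the positive metric to the first zero of the continuous function $Y$, and reverse the parameter. ∎

### Step 1: the trap

*Claim.* There is a metric $h$ on $S^m$, flat near $o$, with $\tau=Y(S^m,h)>0$ as small as we like, and a nonzero Lipschitz function $\varphi$ compactly supported in $S^m\setminus\{o\}$, such that
$$J_{\hat h}(\varphi)\le(1+\varepsilon)(\tau/a_m)^{m/N}.\tag{5}$$
Here $\hat h=G^{p-2}h$, where $G$ is the Green function of $L_h$ with pole $o$. Up to scale, $\hat h$ depends only on the conformal class of $h$.

Apply Lemma 7 to $S^m$ and take $\theta_j\downarrow0$. Let $k_j$ be a unit-volume Yamabe metric conformal to $h_{\theta_j}$. Its scalar curvature $\tau_j>0$ tends to $0$. By (R), Harnack's inequality and Schauder estimates, a subsequence of $k_j$ converges smoothly to a scalar-flat metric.

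Let $G_j$ be the multiple of the Green function of $L_{k_j}$ with $G_j(y_0)=1$ at a fixed point $y_0\ne o$. By Harnack's inequality, a subsequence converges locally uniformly to a positive harmonic function on $S^m\setminus\{o\}$. This limit extends superharmonically to the closed manifold, so it is constant. Thus $G_j\to1$ away from $o$.

Fix $\eta\in(0,1)$. Put $\hat k_j=G_j^{p-2}k_j$ and $\varphi_j=(G_j^{-1}-\eta)_+$. The function $\varphi_j$ vanishes near $o$. Conformal covariance gives
$$-a_m\Delta_{\hat k_j}(G_j^{-1})=\tau_jG_j^{1-p}.$$
Multiplying by $\varphi_j$ and integrating, we obtain
$$a_m\int|\nabla\varphi_j|_{\hat k_j}^2\,dv_{\hat k_j}=\tau_j\int(1-\eta G_j)_+\,dv_{k_j}\le\tau_j.$$
For $b\in\{2,q\}$,
$$\int\varphi_j^b\,dv_{\hat k_j}=\int(1-\eta G_j)_+^b\,G_j^{p-b}\,dv_{k_j}\longrightarrow(1-\eta)^b.$$
Dominated convergence applies here because $b<p$, so the integrand is at most $\eta^{b-p}$. Therefore
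$$\limsup_j\ (\tau_j/a_m)^{-m/N}J_{\hat k_j}(\varphi_j)\le(1-\eta)^{-2m/N}.$$
Choosing $\eta$ small and then $j$ large proves the claim.

### Step 2: attaching the trap

By Lemma 7, every sufficiently small positive number is the Yamabe constant of a metric on $M$ that is flat near a point $o'$. Fix $h,\tau,\varphi$ as in Step 1, and such a metric $h'$ on $M$ with
$$\tau/(1+\varepsilon)<\tau':=Y(M,h')<\tau.$$

We use Kobayashi's long-neck construction [10]. Conformally change the punctured flat neighbourhoods of $o$ and $o'$ into half-cylinders. For each integer $\ell$, truncate and join them to form a neck $S^{m-1}\times[0,\ell^2]$. This gives a metric $\gamma_\ell$ on $M\#S^m\cong M$.

The sphere side together with the neck is conformal to an open set $U_\ell\subset(S^m\setminus\{o\},h)$, and these sets exhaust $S^m\setminus\{o\}$. The analogous statement holds on the $M$ side. Since points have zero capacity, $Y_\ell:=Y(M,\gamma_\ell)$ satisfies $\limsup Y_\ell\le\tau'$.

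Let $w_\ell>0$ be a minimizer with $\|w_\ell\|_p=1$. Then $g_\ell=w_\ell^{p-2}\gamma_\ell$ is a unit-volume Yamabe metric with scalar curvature $Y_\ell$.

Divide the neck into $\ell$ segments of length $\ell$. One of them, $Z$, satisfies $\int_Zw_\ell^p\le1/\ell$. Choose nonnegative cutoffs with $\chi^2+\chi'^2=1$ and gradients $O(1/\ell)$, where $\chi=1$ on the sphere side of $Z$ and $\chi'=1$ on the $M$ side. Put
$$\alpha_\ell=\int(\chi w_\ell)^p,\qquad\alpha'_\ell=\int(\chi'w_\ell)^p.$$
Both lie in $[0,1]$, and $\alpha_\ell+\alpha'_\ell\to1$.

Let $E$ be the quadratic form of $L_{\gamma_\ell}$. Then
$$Y_\ell=E(\chi w_\ell)+E(\chi'w_\ell)-a_m\int_Z(|\nabla\chi|^2+|\nabla\chi'|^2)w_\ell^2.$$
By Hölder's inequality the last term is $O(\ell^{-2+2/m})$. Hence
$$Y_\ell\ge\tau\alpha_\ell^{2/p}+\tau'(\alpha_\ell')^{2/p}-o(1)\ge\tau'+(\tau-\tau')\alpha_\ell-o(1).$$
It follows that $Y_\ell\to\tau'$ and $\alpha_\ell\to0$.

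### Step 3: the strong confinement limit

On $U_\ell$ write $g_\ell=v_\ell^{p-2}h$, so that $L_hv_\ell=Y_\ell v_\ell^{p-1}$. For compact $K\subset S^m\setminus\{o\}$ and large $\ell$,
$$\int_Kv_\ell^p\,dv_h\le\alpha_\ell+1/\ell\to0.$$
By (R), $v_\ell\to0$ locally uniformly.

By Harnack's inequality, a subsequence of $v_\ell/v_\ell(y_0)$ converges locally uniformly to a positive solution of $L_hG=0$ on $S^m\setminus\{o\}$. By Bôcher's theorem and the invertibility of $L_h$, this solution is a positive multiple of the Green function.

Thus there are numbers $\delta_\ell\to0$ such that $\delta_\ell^{-2}g_\ell\to\hat h$ uniformly on the support of $\varphi$. In the metrics $g_\ell$ we therefore have
$$J_{g_\ell}(\varphi)\to J_{\hat h}(\varphi),\qquad\|\varphi\|_2^2/\|\nabla\varphi\|_2^2=O(\delta_\ell^2).$$
Now (4) and (5) give
$$\limsup_\ell S_{g_\ell}(tY_\ell/a_m)\le(1+\varepsilon)\kappa(\tau/a_m)^{m/N}\le(1+\varepsilon)^2\kappa(\tau'/a_m)^{m/N}.$$
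Since $Y_\ell\to\tau'>0$, the metric $g_\ell$ satisfies Proposition 6 for large $\ell$ in the subsequence. This proves Proposition 6 and Theorem 1. ∎

## 4. Proof of Theorem 2

We first take $M=S^m$ and $\lambda=\lambda_{m,n}$. Passing from cylindrical symmetry to hyperbolic space is a known device; see [13]. We combine it with a weighted rearrangement.

### Step 1: change of variables

Schwarz symmetrization on each slice $\{y\}\times\mathbb R^n$ preserves Lebesgue norms and does not increase $\|\nabla_xu\|_2$. It is an $L^2$-contraction, so it does not increase $\|\nabla_yu\|_2$ either. Since $n\ge2$, the set $\{x=0\}$ has zero capacity. It therefore suffices to consider nonnegative Lipschitz functions $u(r,y)$, with $r=|x|$, compactly supported in $(0,\infty)\times S^m$.

Put $d=n-1\in\{1,2\}$. Let $\gamma=1/9$ if $m=n=2$, and $\gamma=0$ otherwise. Define
$$\rho=\frac{\sinh r}{r},\qquad P=(\sinh r)^{-(m-1)/2}\rho^{-\gamma/2},\qquad u=r^{-d/2}Pw.$$

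The metric $(dr^2+g_{S^m})/\sinh^2r$ is that of hyperbolic space $\mathbb H^{m+1}$ in polar coordinates. The centre is at $r=\infty$, and the distance to it is $\log\coth(r/2)$. The centred balls are thus the sets $\{r>r_0\}$. Let $dV$ be hyperbolic volume and put $d\nu=\rho^\gamma dV$. This measure is finite on balls.

Integration by parts in $r$ gives
$$\int(u_r^2+|\nabla_yu|^2+\lambda u^2)\,r^d\,dr\,dy=\int\rho^{-\gamma}|\nabla w|_{\mathbb H}^2\,dV-\int Ww^2\,d\nu,\tag{6}$$
and direct substitution gives
$$\int u^q\,r^d\,dr\,dy=\int Kw^q\,d\nu.\tag{7}$$
Here
$$W=\Big(\frac{P''}{P}-\lambda+\frac{d(2-d)}{4r^2}\Big)\rho^{-2\gamma}\sinh^2r,\qquad K=\rho^{\,2(d-\gamma(N-1))/(N-2)}.$$

### Step 2: $K$ and $W$ are positive and nondecreasing in $r$

For $K$ this holds because $\rho$ is increasing and the exponent is positive. If $\gamma=0$ and $\lambda=(m-1)^2/4$, then
$$W=\tfrac14\big(m^2-1+d(2-d)\rho^2\big),$$
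which is positive and nondecreasing.

Now let $m=n=2$, $\gamma=1/9$ and $\lambda=8/27$. Put $z=r\coth r-1>0$ and $\zeta=\rho^{-2}$. Then
$$r\rho'=z\rho,\qquad rz'=1+z-\zeta,\qquad r^2=(1+z)^2-\zeta,\qquad\frac{rP'}{P}=-\frac12-\frac59z.$$
Substituting,
$$81\,W=\rho^{16/9}\,(12-3z+z^2+69\zeta)>0.$$
Differentiating,
$$81\,\rho^{-16/9}\,rW'=\tfrac{16}9z^3-\tfrac{10}3z^2+\tfrac{61}3z-3+3\zeta-\tfrac{52}3z\zeta.\tag{8}$$

We use the classical inequalities
$$1-z\le\zeta\le\frac1{1+z}.$$
The first is equivalent to
$$r^2+r\sinh r\cosh r-2\sinh^2r=\sum_{j\ge3}\Big(\frac j2-1\Big)\frac{(2r)^{2j}}{(2j)!}\ge0.$$
The second says that $\sinh r\,(\cosh r)^{-1/3}\ge r$. It holds because the derivative of the left side is $\frac13(2\cosh^{2/3}r+\cosh^{-4/3}r)\ge1$.

Use the lower bound for $\zeta$ in the term $3\zeta$ of (8), and the upper bound in the last term. The right side of (8) is then at least
$$\frac{z^2(16z^2-14z+126)}{9(1+z)}>0.$$

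### Step 3: rearrangement

Let $\Omega\subset\mathbb H^{m+1}$ be bounded, and let $D=\{r>r_0\}$ satisfy $\nu(D)=\nu(\Omega)$. Since $\rho$ is increasing,
$$\rho(r_0)^\gamma\,V(\Omega\setminus D)\ge\nu(\Omega\setminus D)=\nu(D\setminus\Omega)\ge\rho(r_0)^\gamma\,V(D\setminus\Omega).$$
Hence $V(\Omega)\ge V(D)$. The hyperbolic isoperimetric inequality then gives
$$\operatorname{Area}(\partial\Omega)\ge\operatorname{Area}(\partial D)=:I(\nu(\Omega)).$$

Let $w^*(r)$ be the nondecreasing function that is $\nu$-equimeasurable with $w$. Put $F(t)=\nu\{w>t\}$. We follow the usual Pólya–Szegő argument. By the coarea formula,
$$\int_{t_1}^{t_2}I(F(t))\,dt\le\|\nabla w\|_\infty\,\nu\{t_1<w<t_2\},$$
so $w^*$ is locally Lipschitz on $(0,\infty)$. By the coarea formula and Cauchy–Schwarz, for almost every $t\in(0,\max w)$,
$$I(F(t))^2\le\operatorname{Area}\{w=t\}^2\le-F'(t)\int_{\{w=t\}}\rho^{-\gamma}|\nabla w|_{\mathbb H}.$$
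For $w^*$ both inequalities are equalities. Dividing by $-F'(t)$ and integrating yields
$$\int\rho^{-\gamma}|\nabla w^*|_{\mathbb H}^2\,dV\le\int\rho^{-\gamma}|\nabla w|_{\mathbb H}^2\,dV.$$
By Step 2 and the Hardy–Littlewood inequality, replacing $w$ by $w^*$ does not decrease $\int Ww^2d\nu$ or $\int Kw^qd\nu$.

The function $w^*$ is bounded and vanishes near $r=0$. Also $P$, $P'$ and $P''$ decay exponentially. Hence $u^*=r^{-d/2}Pw^*$ lies in $H^1(\mathbb R^n)$, and (6) and (7) hold for it with no boundary terms.

So $u^*$ is independent of $y$, has no larger energy than $u$, and has no smaller $L^q$ norm. This proves $S_{S^m}(\lambda_{m,n})=\bar S_{S^m}(\lambda_{m,n})$.

### Step 4: general $M$ and $\lambda$

Bérard, Besson and Gallot [5] proved that the volume-normalized isoperimetric profile of $M$ is at least $\beta$ times that of $S^m$. Rearrange each $|u(\cdot,x)|$ to a rotationally symmetric function on $S^m$, using normalized volumes on both manifolds. This gives a function $u^\sharp$ with the same normalized Lebesgue norms, and
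$$\|\nabla_xu^\sharp\|_2\le\|\nabla_xu\|_2,\qquad\beta\|\nabla_yu^\sharp\|_2\le\|\nabla_yu\|_2.$$

Write $\lambda=\theta\lambda_{m,n}$ with $\theta\le\beta^2$. With normalized volumes,
$$\int(|\nabla u|^2+\lambda u^2)\ge\int|\nabla_xu^\sharp|^2+\theta\int\big(|\nabla_yu^\sharp|^2+\lambda_{m,n}(u^\sharp)^2\big)\ge\kappa(\theta\lambda_{m,n})^{m/N}\|u\|_q^2.$$
The last step is the result of Step 3 after rescaling $x$ by $\sqrt\theta$. Hence $S_g(\lambda)=\bar S_g(\lambda)$.

Finally, let $M=S^m/\Gamma$ with $\Gamma$ nontrivial. Every $\Gamma$-orbit has vector sum zero, so it meets every closed hemisphere. Thus $\operatorname{diam}M\le\pi/2$. For $n=2$ there are two cases to check:

- If $m=2$, then $s/a_N=1/3$ and $\beta^2\lambda_{2,2}\ge8\sqrt2/27>1/3$.
- If $m=3$, then $s/a_N=9/8$ and $\beta^2\lambda_{3,2}\ge(2\pi/(\pi+2))^{2/3}>9/8$.

This proves Theorem 2. ∎

## 5. Proofs of Theorem 3 and Corollary 4

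In this section $M=S^m$, and we drop the subscript $g$. Since $m(m-1)/a_N\ge\lambda_{m,n}$, Theorem 2 gives
$$Y(S^m\times\mathbb R^n)\ge a_N\bar S(\lambda_{m,n})=\Big(\frac{a_N\lambda_{m,n}}{m(m-1)}\Big)^{m/N}Y_{\mathbb R^n}(S^m\times\mathbb R^n).$$
This yields the factors stated in Theorem 3.

### The constant $B$

Del Pino and Dolbeault [7] proved that, for $f$ on $\mathbb R^2$ and $\epsilon>0$,
$$\int|f|^{2+2\epsilon}\le\Big(1+\frac\epsilon2\Big)^{\epsilon/2-1}\Big(\frac1\pi\int|\nabla f|^2\Big)^{\epsilon/2}\int|f|^{2+\epsilon},$$
with equality for $f=(1+|x|^2)^{-1/\epsilon}$. Chaining these inequalities for $\epsilon=1,\frac12,\frac14,\dots$ gives
$$\|f\|_4^4\le\frac{\|\nabla f\|_2^2\|f\|_2^2}{\pi\Pi},\qquad\log\Pi=\sum_{j\ge1}(1-2^{-j})\log(1+2^{-j}).$$
The first nine terms of the series exceed, respectively,
$$0.2027,\ 0.1673,\ 0.1030,\ 0.0568,\ 0.0298,\ 0.0152,\ 0.0077,\ 0.0038,\ 0.0019.$$
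These add up to $0.5882>\log1.8$. So for $m=n=2$ we have $\kappa^2\ge4\pi\Pi>7.2\pi$, and
$$\big(6\bar S(8/27)\big)^2=36\,\kappa^2\cdot4\pi\cdot\tfrac8{27}>307.2\,\pi^2=B^2.\tag{9}$$

### Surgery constants

Let $\mathbb H_c^n$ be the simply connected space of curvature $-c^2$, and put $\mu_c=Y(S^m\times\mathbb H^n_c)$. We use the following facts from [4, §§2–3], valid for $n\in\{2,3\}$ and $m\ge2$:

- $\Lambda_{N,n-1}\ge\inf_{0\le c\le1}\mu_c$.
- $\mu_1=\sigma(S^N)$.
- $\mu_c$ can be computed using functions that are radial on $\mathbb H^n_c$.

For such a function $u$, put $f=c^{-1}\sinh(cr)\ge r$. Regard $\tilde u=(f/r)^{d/2}u$ as a function on $S^m\times\mathbb R^n$. Then
$$\|\tilde u\|_2=\|u\|_2,\qquad\|\nabla_y\tilde u\|_2=\|\nabla_yu\|_2,\qquad\|\tilde u\|_q\ge\|u\|_q.$$
Integration by parts gives
$$\int u_r^2f^d\,dr=\int\Big[\tilde u_r^2+\Big(\frac{d^2c^2}4+\frac{d(2-d)}4\big(r^{-2}-f^{-2}\big)\Big)\tilde u^2\Big]r^d\,dr.$$
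The term containing $d(2-d)$ is nonnegative. The scalar curvature of the product is $m(m-1)-c^2n(n-1)$. Therefore
$$\mu_c\ge a_NS(\lambda(c)),\qquad\lambda(c)=(1-c^2)\frac{m(m-1)}{a_N}+c^2\frac{(m-1)^2}4\ge\frac{(m-1)^2}4.$$
Theorem 2 now gives the stated bound for $\Lambda_{N,n-1}$.

For $m=n=2$ we have $\lambda(c)=\frac13-\frac{c^2}{12}$. This is at least $8/27$ when $c\le2/3$. In that range $\mu_c\ge B$ by (9).

For the remaining range, rescale $\mathbb H^2_c$ to $\mathbb H^2_1$:
$$c\,\mu_c=\inf_{\|u\|_4=1}\int_{S^2\times\mathbb H^2_1}\big(6c^2|\nabla_xu|^2+6|\nabla_yu|^2+2(1-c^2)u^2\big).$$
The right side is an infimum of affine functions of $c^2$, so it is concave in $c^2$. The inequality
$$c\,\mu_c\ge B\big(\tfrac13+\tfrac34c^2\big)$$
holds at $c=2/3$. It also holds at $c=1$, because $\mu_1=8\sqrt6\,\pi>\frac{13}{12}B$. By concavity it holds on $[2/3,1]$. Since $\frac13+\frac34c^2\ge c$, we get $\mu_c\ge B$ there as well. This proves Theorem 3. ∎

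### Proof of Corollary 4

Part 1 follows from (1) and Theorem 3.

For part 2, a rational surface is diffeomorphic to $S^2\times S^2$ or to $\mathbb{CP}^2\#k\overline{\mathbb{CP}}{}^2$. The first case is covered by part 1. The second follows from Kobayashi's inequality $\sigma(X\#X')\ge\min\{\sigma(X),\sigma(X')\}$ for positive invariants [10].

For part 3, connected sums of copies of $S^1\times S^3$ have $\sigma=\sigma(S^4)$ [10]. Surgery on circles representing the relators produces any given finitely presented group. Since $\Lambda_{4,1}\ge B$, the resulting manifold has $\sigma\ge B>55$. ∎
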